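# The metric entropy of deep Barron spaces and a strict depth hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the metric entropy exponent of ReLU networks with bounded path norm and unlimited width, for every depth and every input dimension $d\ge2$. The exponent increases strictly with depth, so each additional layer strictly enlarges the associated Barron space. For $d\ge3$ we also determine, at each depth, the optimal exponent for approximating Hölder functions under a norm constraint.

## 1. Problem and results

Let $\Omega=[0,1]^d$ and $\sigma(t)=\max\{t,0\}$. Define

$$V_0=\{w\cdot x+b:\ |w|_1+|b|\le1\},\qquad V_{L+1}=\overline{\operatorname{conv}}\{\pm\sigma(f):f\in V_L\},$$

with closure in $C(\Omega)$. Thus $V_L$ is the closure of the ReLU networks with $L$ hidden layers, arbitrary width, and $\ell^1$ path norm at most one. It is the unit ball of a Banach space $W^L$, whose norm we denote by $\|\cdot\|_{(L)}$.

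These are the multilayer Barron (or neural tree) spaces of E and Wojtowytsch [5], and the deep ReLU variation spaces of Nakhleh and Nowak [11]. The ball $KV_L$ is the closure of the norm-constrained class of Jiao, Wang and Yang [7], with unlimited width.

Write $H_p(F,\varepsilon)$ for the logarithm of the $\varepsilon$-covering number of $F$ in $L^p(\Omega)$. How large is $V_L$, and does every layer enlarge $W^L$?

### Previous results

- **Entropy.** Siegel and Xu [15] proved $H_2(V_1,\varepsilon)\asymp\varepsilon^{-2d/(d+3)}$. For $L\ge2$, the upper bounds in [3, 11] have exponent $2$, and the lower bound in [11] is the one inherited from $V_1$.
- **Depth.** For $d=1$ all the spaces $W^L$, $L\ge1$, coincide [11]. For $d\ge2$ one has $W^1\ne W^2$ [6]; see [12] for a quantitative separation of these two depths. I know of no earlier proof that $W^L\ne W^{L+1}$ for any $L\ge2$. The hierarchy in [18] concerns network width in growing dimension.
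- **Approximation.** For $\beta$-Hölder functions and norm budget $K$, [7] gives the upper bound $K^{-\beta/(d+1)}$ at sufficient depth, and the lower bound $K^{-2\beta/(d-2\beta)}$ at fixed depth when $d>2\beta$. Yang and Zhou [17] improved the upper bound to $K^{-2\beta/(d+3-2\beta)}$, using one hidden layer.

### New results

For $d\ge3$ put

$$s_1=\frac{d+3}2,\qquad s_{L+1}=\frac d2+2-\frac d{s_L}.\tag{1}$$

For $d=2$ put

$$s_L=2+\frac1{2^{L+1}-2}.\tag{2}$$

In both cases $s_L$ decreases strictly to $\max\{2,d/2\}$. For (1), this holds because the recursion map is increasing and $s_L-s_{L+1}=(s_L-2)(s_L-d/2)/s_L$. For example, $d=4$ gives $7/2,\ 20/7,\ 13/5,\dots$

Constants $c,C$, and those implicit in $\lesssim$, may depend on $d,L,p,\beta$ and on fixed bump functions.

**Theorem 1 (entropy).** Let $d\ge2$, $L\ge1$ and $1\le p\le\infty$. For small $\varepsilon$,

$$\varepsilon^{-d/s_L}\log^{-C}(1/\varepsilon)\ \le\ H_p(V_L,\varepsilon)\ \le\ \varepsilon^{-d/s_L}\log^{C}(1/\varepsilon).$$

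If $d\ge4$ and $p<\infty$, then $H_p(V_L,\varepsilon)\asymp\varepsilon^{-d/s_L}$.

**Theorem 2 (depth hierarchy).** For every $d\ge2$,

$$W^1\subsetneq W^2\subsetneq W^3\subsetneq\cdots.$$

More precisely, for large $K$,

$$\sup_{f\in V_{L+1}}\ \inf_{g\in KV_L}\|f-g\|_{L^1}\ \ge\ K^{-s_{L+1}/(s_L-s_{L+1})}\log^{-C}K.$$

Let $\mathcal H^\beta$ be the unit ball of the Hölder space $C^\beta(\mathbb R^d)$, restricted to $\Omega$.

**Theorem 3 (approximation).** Let $d\ge3$ and $L\ge1$. Then $\mathcal H^\beta\subset W^L$ if $\beta>s_L$, and $\mathcal H^\beta\not\subset W^L$ if $0<\beta<s_L$. In the latter case, for $1\le p\le\infty$ and large $K$,

$$K^{-\beta/(s_L-\beta)}\log^{-C}K\ \lesssim\ \sup_{f\in\mathcal H^\beta}\inf_{g\in KV_L}\|f-g\|_{L^p}\ \lesssim\ K^{-\beta/(s_L-\beta)}.$$

For $d\ge4$ the logarithm can be omitted.

For every $L\ge2$, this improves both the upper bound of [17] and the lower bound of [7]. For $d\ge4$, the exponent in the latter is the limit as $L\to\infty$, and no finite depth attains it.

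By the entropy characterization of Yang and Barron [16], Theorem 1 also gives the minimax squared $L^2$ risk for regression over $V_L$, with uniform design and Gaussian noise. For $d\ge4$ and $n$ samples, it is of order $n^{-2s_L/(2s_L+d)}$.

We do not determine the logarithmic factors for $d\le3$ or $p=\infty$ in Theorem 1, and we do not claim Theorem 3 for $d=2$.

### The idea

Caragea, Petersen and Voigtlaender [4] control a nonlinearity applied to a Barron function by combining two facts. The inner function can be approximated uniformly, and the tube where the nonlinearity is felt has small measure. They also separate Barron-type spaces using the bounded variation of derivatives along lines, which makes an oscillation of frequency $R$ cost $R^2$.

We apply these devices to the interface $\{f=0\}$ created by each new layer. If $f$ is known uniformly to accuracy $\eta$, then so are the second differences of $\sigma(f)$ at scale $\delta$. By bounded variation, these differences have mean size $O(\delta^2)$. Their root-mean-square uncertainty is therefore $O(\min\{\eta,\delta\sqrt\eta\})$, and chaining this estimate gives (1). An optimal transport argument makes it work on arbitrary point sets, replacing the tube-compatibility assumption of [4].

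For the matching lower bound, one new layer multiplies a function from the previous depth by univariate oscillations of cost $R^2$.

## 2. Preliminaries

**Lemma 4.** Let $L\ge0$.

**(a)** We have $\|f\|_\infty\le\|f\|_{(L)}$, $\|1\|_{(L)}\le1$ and $\|f\|_{(L+1)}\le2\|f\|_{(L)}$. Every $f\in V_L$ is $1$-Lipschitz. It is also the restriction of a difference of two convex $1$-Lipschitz functions on $\mathbb R^d$.

**(b)** If $\|f\|_\infty\le A$ and $F\in C^2[-A,A]$, then

$$\|F(f)\|_{(L+1)}\le|F(0)|+2|F'(0)|\,\|f\|_{(L)}+(\|f\|_{(L)}+A)\int_{-A}^A|F''|.$$

**(c)** For each $k$,

$$\|f_1\cdots f_k\|_{(L+1)}\le C_k\sum_i\|f_i\|_{(L)}\prod_{j\ne i}\|f_j\|_\infty.$$

**(d)** (Mao, Siegel and Xu [9].) $\|f|_\Omega\|_{(1)}\lesssim\|f\|_{H^{(d+3)/2}(\mathbb R^d)}$.

*Proof.* (a) Use induction and the identities $f=\sigma(f)-\sigma(-f)$ and $\sigma(u-u')=\max\{u,u'\}-u'$. The difference-of-convex representation is preserved by signs and convex combinations. It is preserved by uniform limits by Arzelà–Ascoli, after normalizing $u'(0)=0$.

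(b) Use

$$F(y)=F(0)+F'(0)y+\int_0^A\big[F''(t)\sigma(y-t)+F''(-t)\sigma(-y-t)\big]dt.$$

(c) Normalize $\|f_i\|_\infty=1$, so that $\|f_i\|_{(L)}\ge1$. By polarization, the product is a fixed linear combination of the functions $(\sum_i\pm f_i)^k$. Apply (b).

(d) By density, assume that $f$ is Schwartz. Fourier inversion in polar coordinates gives $f(x)=c\int_{S^{d-1}}F_\theta(\theta\cdot x)\,d\theta$, where $\widehat{F_\theta}(r)=|r|^{d-1}\hat f(r\theta)$. By (b), $\|F_\theta(\theta\cdot x)\|_{(1)}\lesssim\|F_\theta\|_{H^2(\mathbb R)}$. Finally,

$$\int\|F_\theta\|_{H^2}^2\,d\theta\lesssim\int(1+|\xi|^2)^2|\xi|^{d-1}|\hat f(\xi)|^2d\xi.\qquad\square$$

A finite set $S$ is *$t$-shattered* by a class $F$ if there is a function $a:S\to\mathbb R$ with the following property: for each $S'\subset S$, some $f\in F$ satisfies $f\ge a+t$ on $S'$ and $f\le a$ on $S\setminus S'$. Let $v(F,t)$ be the largest size of such a set.

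If $F$ is convex and symmetric, taking half-differences shows that it realizes every sign pattern on $S$ with absolute values at least $t/2$.

We use three published results. Here $N$ denotes a covering number.

**(T1)** [1] If $F\subset[-B,B]^n$ and $0<\varepsilon\le B$, then

$$\log N(F,\varepsilon,\ell^\infty)\le C\,v(F,c\varepsilon)\log^2(2Bn/\varepsilon).$$

**(T2)** [13, Theorem 1.3 and its $L^p$ extension stated there] Suppose that, for some $A>2$, we have $v(F,At)\le\frac12v(F,t)$ for all $t>0$. Then, for $p<\infty$ and every finitely supported probability measure $\mu$,

$$\log N(F,\varepsilon,L^p(\mu))\le C\,v(F,c\varepsilon),$$

with constants depending only on $A$ and $p$.

**(T3)** (Šidák [14].) The centered Gaussian measure of an intersection of symmetric slabs is at least the product of their measures.

We also use standard Gaussian chaining. Each level of a chain with $N$ links of Euclidean length at most $b$ contributes $O(b\sqrt{\log 2N})$ to the expected supremum.

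## 3. The construction for $d\ge3$

**Proposition 5.** Let $\varphi=\varphi_1\otimes\cdots\otimes\varphi_d$ with $\varphi_i\in C_c^{d+2}(\mathbb R)$. For all $L\ge1$, all real $R\ge1$, and all coefficients $|a_j|\le1$,

$$\Big\|\sum_{j\in\mathbb Z^d}a_j\varphi(Rx-j)\Big\|_{(L)}\lesssim R^{s_L}.$$

*Proof.* Discard the terms that vanish on $\Omega$. The remaining sum has $L^2(\mathbb R^d)$ norm $O(1)$ and $H^{d+2}$ norm $O(R^{d+2})$. Interpolation and Lemma 4(d) prove the case $L=1$.

Assume the result at depth $L$, for all such $\varphi$. Put

$$n=\lfloor R^{1-2/s_L}\rfloor,\qquad M=R/n,$$

so that $M\ge1$ and $M^{s_L}\lesssim R^2$. Write $j=nq+y$, with $q\in\mathbb Z^d$ and $y\in\{0,\dots,n-1\}^d$.

Choose an integer $A\ge1$ such that all $\varphi_i$ are supported in $[-A,A]$. Splitting the sum into boundedly many parts, we may assume that $q$ ranges over a finite subset $\Gamma_0$ of one coset $\Gamma=\Gamma_1\times\dots\times\Gamma_d$ of $(2A+3)\mathbb Z^d$.

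*Step 1: product sign arrays cost $O(R^2)$.* Suppose that

$$a_{nq+y}=b_q\,e_1(y_1)\cdots e_d(y_d),\qquad b_q,\ e_i(y_i)\in\{\pm1\}.\tag{3}$$

Take a smooth tensor-product bump $\psi$ that equals $1$ on $[-A,A+1]^d$ and is supported in $(-A-1,A+2)^d$. Define

$$g(x)=\sum_{q\in\Gamma_0}b_q\psi(Mx-q),\qquad c_i(t)=\sum_{q_i\in\Gamma_i}\sum_{y_i=0}^{n-1}e_i(y_i)\varphi_i(Rt-nq_i-y_i).$$

The functions $\psi(Mx-q)$, $q\in\Gamma$, have disjoint supports. Moreover, $\psi(Mx-q)=1$ on the support of $\varphi(Rx-nq-y)$. Hence the sum with coefficients (3) equals $g(x)\prod_ic_i(x_i)$.

All these factors are uniformly bounded. By induction, $\|g\|_{(L)}\lesssim M^{s_L}\lesssim R^2$. By Lemma 4(a,b), $\|c_i(x_i)\|_{(L)}\lesssim R^2$. Lemma 4(c) now bounds the $(L+1)$-norm of the product by $CR^2$.

*Step 2: arbitrary arrays.* This is the dual form of Littlewood's mixed-norm inequality. Let $e=e_1\otimes\dots\otimes e_d$, with independent uniform signs. Iterating Khintchine's fourth-moment inequality gives $\mathbb E\langle T,e\rangle^4\le3^d\|T\|_{\ell^2}^4$. By Hölder's inequality, $\mathbb E|\langle T,e\rangle|\ge3^{-d/2}\|T\|_{\ell^2}$.

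Consequently, for any array $T=(T_q(y))$,

$$\langle a,T\rangle\le n^{d/2}\sum_q\|T_q\|_{\ell^2}\le(3n)^{d/2}\,\mathbb E\sum_q|\langle T_q,e\rangle|\le(3n)^{d/2}\max_{b,e}\langle T,b\otimes e\rangle.$$

By the separation theorem, $(3n)^{-d/2}a$ is a convex combination of arrays (3). The total cost is therefore at most

$$Cn^{d/2}R^2\le CR^{d/2+2-d/s_L}=CR^{s_{L+1}}.\qquad\square$$

Take $R$ to be an integer and $\varphi\ne0$ supported in $(0,1)^d$. Then $V_L$ contains all signed sums of $R^d$ disjoint bumps of height $cR^{-s_L}$. With the Varshamov–Gilbert bound, this gives, for small $\varepsilon$,

$$v(V_L,\varepsilon)\gtrsim\varepsilon^{-d/s_L},\qquad H_1(V_L,\varepsilon)\gtrsim\varepsilon^{-d/s_L}.\tag{4}$$

## 4. Second differences on arbitrary point sets

The next lemma supplies the small exceptional set. Its proof is a discrete form of the Alexandrov–Bakelman–Pucci contact-set argument, combined with Minty's parametrization of monotone graphs.

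**Lemma 6.** Let $x_1,\dots,x_n\in\Omega$ be distinct, with $n\ge2d+2$, and put $\delta=n^{-1/d}$. There are $m\ge n/(2d+4)$ disjoint index sets $S_k$ and functionals

$$\Lambda_ku=\sum_{i\in S_k}\lambda_iu(x_i),\qquad\sum_{i\in S_k}|\lambda_i|=1,$$

such that every convex $1$-Lipschitz $u:\mathbb R^d\to\mathbb R$ satisfies

$$|\Lambda_ku|\le C\delta,\qquad\#\{k:|\Lambda_ku|>\theta\}\le\frac{Cn\delta^2}{\theta}\quad(\theta>0).\tag{5}$$

*Proof.* By the existence theorem for semi-discrete optimal transport [2], there are numbers $a_i$ such that each cell

$$P_i=\{p\in[0,1]^d:\ p\cdot x_i-a_i\ge p\cdot x_j-a_j\text{ for all }j\}$$

has volume $1/n$. Put $Z_i=x_i+P_i\subset[0,2]^d$.

*The groups.* Partition $[0,2]^d$ into $r^d$ congruent cubes, where $r=\lfloor(n/(2d+2))^{1/d}\rfloor$. Their diameter $D$ is $O(\delta)$. Give a cube $Q$ the weight $w_Q=\sum_i\operatorname{vol}(Z_i\cap Q)$.

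For any index set $I$, the cubes meeting $\bigcup_{i\in I}Z_i$ have total weight at least $|I|/n$. By Hall's theorem, we can assign each $i$ to a cube meeting $Z_i$, so that each $Q$ receives at most $\lceil nw_Q\rceil$ indices.

Within each cube, form as many disjoint groups of $d+2$ indices as possible. A cube $Q$ carries at most $nw_Q$ groups. In total, at most $(d+1)r^d\le n/2$ indices are left over. Each group of points is affinely dependent, so it supports a normalized functional $\Lambda_k$ that annihilates affine functions.

*The first bound.* Suppose that $i$ and $j$ are assigned to $Q$. Choose $p\in P_i$ and $p'\in P_j$ with $x_i+p,\ x_j+p'\in Q$. The definition of the cells gives $(p-p')\cdot(x_i-x_j)\ge0$. Thus

$$|x_i-x_j|\le|x_i+p-x_j-p'|\le D,$$

and so $|\Lambda_ku|\le D$.

*The second bound.* Choose subgradients $q_i\in\partial u(x_i)$, so that $|q_i|\le1$. Put

$$E_{ij}=u(x_j)-u(x_i)-q_i\cdot(x_j-x_i)\ge0.$$

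Fix $0<\tau<1/2$. Let $P_i^\tau$ be the set of $p\in[\tau,1-\tau]^d$ for which $i$ maximizes $p\cdot x_i-a_i+\tau u(x_i)$. Put $G_i=P_i^\tau+\tau q_i\subset[0,1]^d$. Substituting into the defining inequalities gives

$$p\cdot(x_i-x_j)-(a_i-a_j)\ge\tau E_{ij}\qquad(p\in G_i,\ \text{all }j).\tag{6}$$

In particular, $G_i\subset P_i$. The sets $P_i^\tau$ cover $[\tau,1-\tau]^d$, so

$$\sum_i\operatorname{vol}(P_i\setminus G_i)\le1-(1-2\tau)^d\le2d\tau.$$

Call $Q$ *good* if it meets some $x_i+G_i$. The other cubes have total weight at most $2d\tau$, and so carry at most $2d\tau n$ groups.

Let $Q$ be good, and fix $i$ and $p\in G_i$ with $x_i+p\in Q$. For any $j$ assigned to $Q$, choose $p'\in P_j$ with $x_j+p'\in Q$. Since $p'\cdot(x_i-x_j)\le a_i-a_j$, inequality (6) gives

$$\tau E_{ij}\le(p-p')\cdot(x_i-x_j)\le\tfrac14|x_i+p-x_j-p'|^2\le D^2/4.$$

Every group in $Q$ therefore satisfies

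$$|\Lambda_ku|=\Big|\sum_{j\in S_k}\lambda_jE_{ij}\Big|\le \frac{D^2}{4\tau}.$$

Take $\tau=D^2/(4\theta)$. If this number is at least $1/2$, the required bound is trivial. $\square$

## 5. Proof of Theorem 1 for $d\ge3$

The lower bound is (4). Put $\alpha_L=d/s_L$. Then $1\le\alpha_L<2$, and $\alpha_L>1$ when $d\ge4$. We prove by induction that

$$v(V_L,t)\lesssim t^{-\alpha_L}\log^C(2/t)\qquad(0<t\le1),\tag{7}$$

with no logarithm when $d\ge4$.

### Why (7) suffices

Apply (T1) on a grid of mesh $\eta$ and use the Lipschitz bound. Then (7) gives

$$H_\infty(V_L,\eta)\lesssim\eta^{-\alpha_L}\log^C(2/\eta).\tag{8}$$

For $d\ge4$, estimates (4) and (7) match, and $v(V_L,t)=0$ for $t>2$. So the hypothesis of (T2) holds for a large $A$. It follows that

$$\log N(V_L,\eta,L^p(\mu))\lesssim\eta^{-\alpha_L}\qquad(p<\infty),\tag{9}$$

uniformly over finitely supported $\mu$. Fine grids and the Lipschitz bound extend (9) to Lebesgue measure. These are the required upper bounds.

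### Setup

Let $L\ge0$, and suppose that $V_{L+1}$ $t$-shatters $n\ge2d+2$ points. Let $\mu$ be their uniform measure. Apply Lemma 6 and define

$$Y(f)=(\Lambda_k\sigma(f))_{k\le m},\qquad Z(\gamma)=\sup_{f\in V_L}|\langle\gamma,Y(f)\rangle|.$$

Given $\gamma\in\mathbb R^m$, some $u\in V_{L+1}$ has the sign of $\gamma_k\lambda_i$ at $x_i$, for all $i\in S_k$, and has absolute value at least $t/2$ there. Since $V_{L+1}$ is the closed absolutely convex hull of $\sigma(V_L)$,

$$\frac t2\sum_k|\gamma_k|\le Z(\gamma).\tag{10}$$

Write $|y|_p=(m^{-1}\sum_k|y_k|^p)^{1/p}$. Let $y=Y(f)-Y(g)$ with $f,g\in V_L$. By Lemmas 4(a) and 6, $|y|_\infty\lesssim\delta$, and the proportion of coordinates exceeding $\theta$ in absolute value is $O(\delta^2/\theta)$. Since the $S_k$ are disjoint, we also have $|y|_p\lesssim\|f-g\|_{L^p(\mu)}$.

Suppose that $\|f-g\|_{L^p(\mu)}\le\eta$, with $2<p<\infty$. Splitting the coordinates at height $a$ gives

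$$|y|_2^2\lesssim\delta^2a+\eta^pa^{2-p}.$$

Take $a=\delta^2(\eta/\delta^2)^{p'}$, where $p'=p/(p-1)$. Then

$$|Y(f)-Y(g)|_2\lesssim\omega_p(\eta):=\min\big\{\eta,\ \delta^2(\eta/\delta^2)^{p'/2}\big\}.\tag{11}$$

This also holds for $p=\infty$ and $p'=1$, by integrating the tail bound up to $C\eta$. In the same way, $Y(0)=0$ and $|Y(f)|_\infty\lesssim\delta$ give $|Y(f)|_2\lesssim\delta^{3/2}$.

From now on, $\gamma$ is a standard Gaussian vector.

### The base case

Let $L=0$. By homogeneity, the supremum defining $Z$ may be taken over the $d$-dimensional surface $|w|_1+|b|=1$. For $j\ge0$, this surface has a uniform $2^{-j}\delta$-net of size $O(n2^{jd})$.

Join each point of the $j$-th net to a nearest point of the preceding net, or to $0$ if $j=0$. Under $Y$, this gives $O(n2^{jd})$ link vectors $y$ at level $j$, each with $|y|_2\lesssim\delta^{3/2}2^{-j/2}$.

Consider the event that $|\langle\gamma,y\rangle|\le2^{j/4}\sqrt m\,|y|_2$ for every $j$ and every link at level $j$. By (T3), its probability is at least

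$$\prod_{j\ge0}\mathbb P(|\gamma_1|\le2^{j/4})^{Cn2^{jd}}\ge e^{-C'm}.$$

On this event, summing along chains gives $Z(\gamma)\lesssim\sqrt m\,\delta^{3/2}$.

The volume of the $\ell^1$ ball gives $\mathbb P(\sum_k|\gamma_k|\le\kappa m)\le(e\kappa)^m$. So, for a small constant $\kappa$, the event contains a vector with $\sum_k|\gamma_k|>\kappa m$. By (10),

$$t\lesssim n^{-1/2}\delta^{3/2}=n^{-s_1/d}.$$

This proves (7) at depth one, with no logarithm.

### The inductive step

Assume (7) at depth $L\ge1$, and write $\alpha=\alpha_L$.

If $d\ge4$, choose $p<\infty$ with $1<p'<\alpha$. Chaining with (9) and (11), over dyadic $\eta\le1$, gives

$$\frac{\mathbb EZ}{\sqrt m}\lesssim\sum_\eta\omega_p(\eta)\eta^{-\alpha/2}\le\sum_{\eta\le\delta^2}\eta^{1-\alpha/2}+\delta^{2-\alpha}\sum_{\eta>\delta^2}\Big(\frac\eta{\delta^2}\Big)^{(p'-\alpha)/2}\lesssim\delta^{2-\alpha}.$$

Taking expectations in (10), we obtain

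$$t\lesssim n^{-1/2-(2-\alpha)/d}=n^{-s_{L+1}/d}.$$

This is (7) at depth $L+1$, with no logarithm.

If $d=3$, use $p=\infty$ and (8). Since $p'=1\le\alpha$, the same computation gives $t\lesssim n^{-s_{L+1}/d}\log^Cn$. This again implies (7) at depth $L+1$. $\square$

## 6. Proof of Theorem 1 for $d=2$

Put $t_L=s_L-2$. Formula (2) says that

$$t_1=\frac12,\qquad t_{L+1}=\frac{t_L}{2(1+t_L)}.$$

### 6.1 Upper bound

All mesh sizes below are dyadic and at most $1$. Let $\mathcal Q_h$ be the closed dyadic squares of side $h$ in $\Omega$. Define

$$o(u,Q)=\inf_{\ell\text{ affine}}\operatorname{Lip}(u-\ell;Q).$$

We first show that

$$\sum_{Q\in\mathcal Q_h}o(u,Q)\lesssim h^{-1}\qquad(u\in V_L).\tag{12}$$

By Lemma 4(a), we may take $u$ convex and $1$-Lipschitz on $\mathbb R^2$. Let $x_Q$ be the center of $Q$, and put

$$S_Q=\sum_{i=1}^2\big[u(x_Q+2he_i)-2u(x_Q)+u(x_Q-2he_i)\big].$$

Subtract from $u$ a supporting affine function at $x_Q$. By convexity, the result lies in $[0,S_Q]$ on the diamond with vertices $x_Q\pm2he_i$. The square $Q$ has distance $h/\sqrt2$ from the boundary of this diamond, so $o(u,Q)\le\sqrt2S_Q/h$. Along each row or column, the corresponding second differences telescope to at most $8h$. Hence $\sum_QS_Q\le16$, which proves (12).

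Let $I_h$ be piecewise bilinear interpolation on $\Gamma_h=\Omega\cap h\mathbb Z^2$. Define the detail vector

$$b_h(u)=(u-I_hu)|_{\Gamma_{h/2}}.$$

At a node in $Q\in\mathcal Q_h$ we have $|b_h(u)|\lesssim h\,o(u,Q)$. Thus, for $u\in V_L$, with unnormalized norms,

$$\|b_h(u)\|_{\ell^1}\lesssim1,\qquad\|b_h(u)\|_{\ell^\infty}\lesssim h.\tag{13}$$

For $h\le\rho$, we also have

$$I_{h/2}u=I_\rho u+\sum_{h\le r\le\rho}I_{r/2}b_r(u).\tag{14}$$

We prove the following estimates together, the first for $L\ge0$ and the second for $L\ge1$:

$$\log N\big(b_h(\sigma V_L),\,C\varepsilon\log(2/h),\,\ell^\infty\big)\lesssim\frac{h^{2t_{L+1}}}{\varepsilon}\log^C\frac2h\qquad(h^3\le\varepsilon\le h),\tag{15}$$

$$\log N\big(b_h(V_L),\,\varepsilon,\,\ell^\infty\big)\lesssim\frac{h^{t_L}}{\varepsilon}\log^C\frac2{h\varepsilon}\qquad(0<\varepsilon\le1).\tag{16}$$

For $L=0$, estimate (15) holds because $V_0$ is finite-dimensional and $h^{2t_1}/\varepsilon\ge1$.

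**(15) at depth $L$ implies (16) at depth $L+1$.** By (13), two vectors of $b_h(\sigma V_L)$ at $\ell^\infty$ distance $\eta$ have Euclidean distance $O(\sqrt\eta)$. Each such vector has Euclidean norm $O(\sqrt h)$.

Chain over dyadic $\varepsilon\in[h^3,h]$. Each level contributes $O(h^{t_{L+1}}\log^C(2/h))$. The remainder contributes $O(h\log(2/h))$, since there are $O(h^{-2})$ coordinates. Therefore

$$\mathbb E\sup_{u\in V_{L+1}}|\langle\gamma,b_h(u)\rangle|=\mathbb E\sup_{f\in V_L}|\langle\gamma,b_h(\sigma f)\rangle|\lesssim h^{t_{L+1}}\log^C(2/h).$$

By Jensen's inequality, deleting coordinates does not increase this expectation. As in (10), the same bound therefore holds for $\varepsilon\,v(b_h(V_{L+1}),\varepsilon)$. Apply (T1).

**(16) at depth $L$ implies (15) at depth $L$.** Choose $\rho\in[h,1]$ with $\rho\asymp h^{1/(1+t_L)}$. Then

$$h/\rho\asymp\rho^{t_L}\asymp h^{2t_{L+1}}.$$

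Encode $f\in V_L$ by the following data:

1. The set $\mathcal B$ of squares $Q\in\mathcal Q_\rho$ with $o(\sigma f,Q)>\varepsilon/h$.
2. The values of $f$ at the corners of these squares, rounded to accuracy $\varepsilon$.
3. For each dyadic $r\in[h,\rho]$, a point within $\varepsilon$ of $b_r(f)$ in the net given by (16).

By (12), $|\mathcal B|\lesssim h/(\rho\varepsilon)$. The logarithm of the number of codes is thus

$$O\big((h/\rho+\rho^{t_L})\,\varepsilon^{-1}\log^C(2/h)\big).$$

Suppose that $f$ and $g$ have the same code. On squares outside $\mathcal B$, both $b_h(\sigma f)$ and $b_h(\sigma g)$ are $O(\varepsilon)$. On squares in $\mathcal B$, formula (14) gives $|f-g|\lesssim\varepsilon\log(2/h)$ at the nodes of $\Gamma_{h/2}$. Since $\sigma$ is $1$-Lipschitz, the same bound holds there for $b_h(\sigma f)-b_h(\sigma g)$. This proves (15), and completes the induction.

Finally, use (14) with $h\asymp\varepsilon$ and $\rho\asymp\varepsilon^{1/s_L}$. We have $\|f-I_{h/2}f\|_\infty\lesssim\varepsilon$. Round the values on $\Gamma_\rho$, and approximate each detail vector to accuracy $\varepsilon/\log(1/\varepsilon)$ using (16). This gives

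$$H_\infty(V_L,C\varepsilon)\lesssim(\rho^{-2}+\rho^{t_L}/\varepsilon)\log^C(1/\varepsilon)\lesssim\varepsilon^{-2/s_L}\log^C(1/\varepsilon).$$

### 6.2 Lower bound

For complex functions, let $\|f\|_{(L)}$ be the sum of the norms of the real and imaginary parts. The norm estimates of Lemma 4 remain valid up to constants. For finite $\Theta\subset\mathbb Z^2$, put

$$G_\Theta(x)=\sum_{k\in\Theta}\gamma_ke^{2\pi ik\cdot x},$$

with independent standard complex Gaussian coefficients. If $\Theta\subset[0,R)^2$ and $R\ge2$, the Salem–Zygmund inequality gives $\mathbb E\|G_\Theta\|_\infty\lesssim R\sqrt{\log R}$.

**Claim.** For every $R\ge2$, there is $\Theta\subset\mathbb Z^2\cap[0,R)^2$ with

$$|\Theta|\gtrsim R^2,\qquad\mathbb E\|G_\Theta\|_{(L)}\lesssim R^{3+t_L}\log^CR.\tag{17}$$

For $L=1$, take all lattice points, multiply by a fixed smooth cutoff, and apply Lemma 4(d).

For the inductive step, we may assume that $R$ is large. Put $M=2^k$ and $n=2^{\lfloor kt_L\rfloor}$, with $k$ maximal subject to $2nM\le R$. Then $n$ divides $M$, $n\asymp M^{t_L}$, and $R\asymp M^{1+t_L}$.

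Take $\Theta\subset[0,M)^2$ from the claim at depth $L$. Define

$$v_\ell=(M,\ell M/n),\qquad\Theta'=\bigcup_{0\le\ell<n}\ \bigcup_{n\le j<2n}(jv_\ell+\Theta).$$

These translates are disjoint and lie in $[0,2nM)^2$, so $|\Theta'|\gtrsim R^2$.

Put $D(z)=n^{-1/2}\sum_{j=n}^{2n-1}e^{2\pi ijz}$. Since the discrete Fourier transform is unitary, $G_{\Theta'}$ has the same distribution as

$$\sum_{0\le\ell,r<n}G^{\ell,r}(x)\,D(v_\ell\cdot x-r/n),$$

where the $G^{\ell,r}$ are independent copies of $G_\Theta$.

We have $\|D\|_\infty=\sqrt n$. The $L^1$ bound for the Dirichlet kernel and Bernstein's inequality give $\int_0^1|D''|\lesssim n^{3/2}\log2n$. By periodicity and Lemma 4(a,b),

$$\|D(v_\ell\cdot x-r/n)\|_{(L)}\lesssim M^2n^{3/2}\log2n.$$

Lemma 4(c) now yields

$$\mathbb E\|G_{\Theta'}\|_{(L+1)}\lesssim n^2\big(M^{3+t_L}n^{1/2}+M^3n^{3/2}\big)\log^CR\lesssim M^{3+7t_L/2}\log^CR.$$

Since $(3+7t_L/2)/(1+t_L)=3+t_{L+1}$, the claim follows.

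Take $\Theta$ as in (17), and put $J=|\Theta|$. By Markov's inequality, there is $\lambda=C\log^CR$ such that, with probability at least $1/2$,

$$\|G_\Theta\|_{(L)}\le\lambda R^{s_L+1},\qquad\|G_\Theta\|_\infty\le\lambda R.$$

A Euclidean ball of radius $\sqrt J/e$ in $\mathbb C^J$ has Gaussian measure at most $(J/e^2)^J/J!\le e^{-J}$. Hence at least $e^J/2$ polynomials satisfying these two bounds are pairwise $\sqrt J/e$-separated in $L^2$. The inequality $\|u\|_{L^2}^2\le\|u\|_{L^1}\|u\|_\infty$ shows that they are $cR/\lambda$-separated in $L^1$.

After division by $\lambda R^{s_L+1}$, their real and imaginary parts lie in $V_L$. Therefore

$$2H_1(V_L,cR^{-s_L}\lambda^{-2})\ge J-\log2\gtrsim R^2.$$

This completes the proof of Theorem 1. $\square$

## 7. Proofs of Theorems 2 and 3

If every member of a class $F$ has $L^1$ distance less than $\varepsilon$ from $KV_L$, then

$$H_1(F,2\varepsilon)\le H_1(V_L,\varepsilon/K).\tag{18}$$

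*Proof of Theorem 2.* Take $F=V_{L+1}$ and

$$\varepsilon=K^{-s_{L+1}/(s_L-s_{L+1})}\log^{-A}K.$$

For a sufficiently large constant $A$ and all large $K$, inequality (18) contradicts Theorem 1. This proves the quantitative statement.

If $W^{L+1}=W^L$, the open mapping theorem would give $V_{L+1}\subset KV_L$ for some $K$, contradicting that statement. $\square$

*Proof of Theorem 3.* Expand $f\in\mathcal H^\beta$ in sufficiently smooth, compactly supported tensor-product wavelets [10]. This gives a uniformly convergent series $f=\sum_{j\ge0}f_j$. Each $f_j$ consists of at most $2^d$ sums of the form in Proposition 5, with $R=2^j$ and coefficients $O(2^{-j\beta})$. Hence

$$\|f_j\|_\infty\lesssim2^{-j\beta},\qquad\|f_j\|_{(L)}\lesssim2^{j(s_L-\beta)}.$$

If $\beta>s_L$, the series converges in $W^L$. If $\beta<s_L$, truncate it at the largest $J$ with $C2^{J(s_L-\beta)}\le K$. The truncation lies in $KV_L$ and has uniform error $O(K^{-\beta/(s_L-\beta)})$.

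For the lower bound, use $H_1(\mathcal H^\beta,\varepsilon)\gtrsim\varepsilon^{-d/\beta}$ [8]. If $d\ge4$, Theorem 1 and (18) give

$$\varepsilon^{-d/\beta}\lesssim(K/\varepsilon)^{d/s_L}$$

for every small $\varepsilon$ exceeding the worst-case $L^1$ error. Thus $\varepsilon\gtrsim K^{-\beta/(s_L-\beta)}$. For $d=3$, the same argument loses a power of $\log K$.

Finally, if $\mathcal H^\beta\subset W^L$, the closed graph theorem would give $\mathcal H^\beta\subset KV_L$ for some $K$. For $\beta<s_L$, this contradicts the lower bound. $\square$
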